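# Non-semiample faces of bounded codimension in the nef cone of $\overline M_{g,n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, Choi found a face of codimension $\lfloor g/2\rfloor$ of the nef cone of $\overline M_{g,n}$ whose general element is not semiample, for $g=2$, $n\ge2$ and for $g\ge3$, $n\ge1$. We replace $\lfloor g/2\rfloor$ by an absolute constant and extend the result to all but finitely many pairs $(g,n)$. The main step is the construction of a nef line bundle on $\overline M_{0,32}$ that is not semiample. It follows that nef divisors on $\overline M_{0,n}$, $\overline M_{1,n}$ and $\overline M_g$ need not be semiample. This answers questions of Fedorchuk, Farkas and Choi.

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic $0$.

### Previous results

Keel [Ke99] showed that the nef classes $\psi_i$ on $\overline M_{g,n}$ are in general not semiample. The strongest result known to us on the extent of this phenomenon is the following.

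**Theorem** (Choi [Ch, Theorem 1.1 and Corollary 1.2]). *If $g=2$, $n\ge2$, or $g\ge3$, $n\ge1$, then $\operatorname{Nef}(\overline M_{g,n})$ has a face of codimension $\lfloor g/2\rfloor$ whose general element is not semiample. If $g\ge3$, $n\ge1$, then $\overline{\mathrm{NE}}(\overline M_{g,n})$ has a non-contractible face of dimension $\lfloor g/2\rfloor$.*

These examples come from Keel's line bundle on the square of a curve of genus at least $2$, and they require a marked point. Whether every nef divisor is semiample was asked for $\overline M_{0,n}$ by Fedorchuk [Fe, Question 1.0.2], for $\overline M_g$ by Farkas [Fa], and for $\overline M_{0,n}$, $\overline M_{1,n}$ and $\overline M_g$ by Choi [Ch, Question 12.1].

On $\overline M_{0,n}$ the answer is positive for $n\le6$, where the space is log Fano. It is also positive for symmetric divisors when $n\le19$ [MS]. For $n\ge7$ the space $\overline M_{0,n}$ is not a Mori dream space [CT, Br], but those proofs do not produce a nef non-semiample divisor on $\overline M_{0,n}$ itself.

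### New results

**Theorem A.** *There is an integer $c<2^{31}$ with the following property. Suppose that $n\ge32$ and $g\ge0$, or that $g\ge2^{32}$ and $n\ge0$. Then:*

1. *$\operatorname{Nef}(\overline M_{g,n})$ has a face $\Phi$ of codimension $c$ whose semiample classes all lie in one proper face of $\Phi$. In particular, no class in the relative interior of $\Phi$ is semiample.*
2. *$\overline M_{g,n}$ carries a nef line bundle that is not semiample.*
3. *$\overline{\mathrm{NE}}(\overline M_{g,n})$ has a face of dimension at most $c$ that is not the relative cone of curves of any morphism to a projective variety.*

Combining this with Choi's theorem for $g<2^{32}$, the codimension is bounded independently of $g$ and $n$ throughout his range. Theorem A also covers $g=0$, $g=1$ and $n=0$, so all three cases of [Ch, Question 12.1] have a negative answer. It follows from the next two theorems.

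**Theorem B.** *There are a nef line bundle $L$ and a curve $T$ on $\overline M_{0,32}$ with $L\cdot T>0$ such that every morphism $\overline M_{0,32}\to\mathbb P^r$ contracting all curves of $L$-degree zero also contracts $T$. In particular, $L$ is not semiample.*

**Theorem C.** *Let $m\ge4$, and suppose that $n\ge m$ or $g\ge2^m$. There is a morphism $\iota:\overline M_{0,m}\to\overline M_{g,n}$ such that:*

1. *$\iota^*$ is surjective on real divisor classes;*
2. *if $\iota^*D$ is nef, then there is a nef $\mathbb Q$-divisor $H$ such that $\iota^*H=0$ and $D+H$ is nef.*

Fedorchuk and Mellit [FM] proved that every F-nef divisor on $\overline M_{0,m}$ is the pullback of a symmetric F-nef divisor on some $\overline M_{0,m'}$. Theorem C is inspired by their result. It concerns actual nefness, and it does not assume the F-conjecture.

The constants are unlikely to be optimal. We do not decide whether codimension one is always attainable [Ch, Question 5.7], and we make no claim in positive characteristic.

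### Idea of the construction

We write down a divisor $\Lambda$ that is nef on a certain union $Y$ of boundary strata of $\overline M_{0,10}$. The curves of $\Lambda$-degree zero in $Y$ glue two projective planes along three concurrent lines, in such a way that no nonconstant map to projective space respects the gluing. This is in the spirit of Kollár's gluing examples [Ko].

The main problem is to make $\Lambda$ nef everywhere without destroying this configuration. Proposition 3.1 does this by adding auxiliary marked points.

## 2. Divisors and configurations

### Notation

For a finite set $S$ with $|S|\ge3$, write $\overline M_S=\overline M_{0,S}$, and let $M_S$ be its interior. For $R\subset S$, let $\pi_R:\overline M_S\to\overline M_R$ be the forgetful map. We often omit pullbacks by forgetful maps from the notation. A set $U$ *cuts* a set $K$ if $K\cap U$ and $K\setminus U$ are both nonempty.

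A *symmetric function* on $S$ is a real-valued function $b$ on subsets of $S$ with $b(\emptyset)=0$ and $b(U)=b(S\setminus U)$. As in [Fe], put
$$D(b)=\sum_{s\in S}b(\{s\})\psi_s-\sum b(U)\delta_U ,$$
where the second sum runs over the boundary divisors $\delta_U=\delta_{S\setminus U}$. Every divisor class has this form. We use the following standard facts.

**(F1)** If $b$ is a symmetric function on $R$, then $\pi_R^*D(b)$ is given by the function $U\mapsto b(U\cap R)$ [AC, §3]. In particular, a symmetric function that depends only on the intersection of $U$ with a fixed three-element set gives the zero class.

**(F2)** A closed boundary stratum is a product $\prod_v\overline M_{\mathcal P_v}$. Here $v$ runs over the components of its general curve, and $\mathcal P_v$ is the partition of $S$ given by the special points of $v$. The restriction of $D(b)$ is the sum of the classes $D(b|_{\mathcal P_v})$, where $b|_{\mathcal P}$ is the restriction of $b$ to unions of parts of $\mathcal P$ [AC, §3]. In particular, if $j_{\mathcal P}:\overline M_{\mathcal P}\to\overline M_S$ attaches fixed tails, then $j_{\mathcal P}^*D(b)=D(b|_{\mathcal P})$.

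**(F3)** The class $\psi_s$ is the pullback of $\mathcal O(1)$ under Kapranov's birational morphism $\overline M_S\to\mathbb P^{|S|-3}$ [Ka]. Fix $s'\ne s$. If $s$ and $s'$ lie on one component of a curve, choose a coordinate on it with $s=\infty$ and $s'=0$. The image of the curve is then $[t_a]_{a\ne s,s'}$, where $t_a$ is the point of that component to which $a$ retracts. For distinct $s,s',s''$, the class $\psi_s$ is the sum of the boundary divisors $\delta_U$ with $s\in U$ and $s',s''\notin U$.

**(F4)** The class $\kappa=\sum\psi_s-\sum\delta_U$ is ample [Co].

For $s\notin R$ and $|R|\ge2$, put $\psi_{s,R}=\pi_{R\cup\{s\}}^*\psi_s$. This class is nef. On sets $U\ni s$, its symmetric function equals $1$ if $U\cap R=\emptyset$, and $0$ otherwise.

For $|Q|=4$, let $H_Q$ be the pullback of the class of a point of $\overline M_Q\cong\mathbb P^1$.

Let $R,R'\subset S$ be disjoint, each with at least two elements. Let $\Delta(R|R')\subset\overline M_S$ be the closed set of curves having a node that separates $R$ from $R'$. It is the preimage of $\delta_R\subset\overline M_{R\cup R'}$. Since dual graphs are trees,
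$$\delta_U\cap\Delta(R|R')=\emptyset\quad\text{if $U$ cuts both $R$ and $R'$.}\tag{2.1}$$
Put
$$N(R|R')=\sum_{|Q\cap R|=|Q\cap R'|=2}H_Q .$$
This class is nef. It has degree zero on every curve in $\Delta(R|R')$, because each $\pi_Q$ in the sum is constant there.

### Configurations

A *configuration* on $S$ consists of a smooth projective curve $C$ and a family $x=(x_s)_{s\in S}$ of points of $\mathbb P^1(k(C))$ taking at least three distinct values. Coincidences among the $x_s$ are allowed. Write $x(R)=\{x_s:s\in R\}$.

The level sets of $x$ form a partition $\mathcal P$ of $S$, called the *type* of $x$. The distinct values define a morphism $C\to\overline M_{\mathcal P}$ whose image meets $M_{\mathcal P}$. Let $\deg_xD$ be the degree of $j_{\mathcal P}^*D$ on $C$. It is unchanged by the action of $\mathrm{PGL}_2(k(C))$ on $x$. By (F2), *the number $\deg_xD(b)$ depends only on the values of $b$ on unions of level sets of $x$.*

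By (F1) and (F2), $\deg_xH_Q$ is the degree of the cross-ratio of $x(Q)$, viewed as a map $C\to\mathbb P^1$, if $|x(Q)|=4$. Otherwise it is zero.

**Lemma 2.1.** *A divisor $D$ on $\overline M_S$ is nef if and only if $\deg_xD\ge0$ for all configurations $x$.*

*Proof.* Necessity is clear. Given an irreducible curve in $\overline M_S$, take the smallest closed stratum $\prod_v\overline M_{\mathcal P_v}$ containing it. The projections to the factors define configurations $x^v$ on the normalization of the curve. By (F2), the degree of $D$ on the curve is $\sum_v\deg_{x^v}D$. ∎

Given $x$, define the *height* $h(R)$ to be the largest degree of a cross-ratio of four distinct elements of $x(R)$. Put $h(R)=0$ if $|x(R)|\le3$. The height depends only on the set $x(R)$.

We write $\alpha\ll\beta$, or $\beta\gg\alpha$, if $\alpha$ is at most a positive constant times $\beta$, with the constant independent of $C$ and $x$.

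**Lemma 2.2.**

(a) *If $0,1,\infty\in x(R)$, then $\max_{s\in R}\deg x_s\le h(R)\le4\max_{s\in R}\deg x_s$. Consequently, $h(R\cup R')\ll h(R)+h(R')$ whenever $|x(R)\cap x(R')|\ge3$.*

(b) *If $D$ is pulled back from $\overline M_R$, then $|\deg_xD|\ll h(R)$.*

(c) *If $x_s\notin x(R)$, then $h(R\cup\{s\})\ll\deg_x\psi_{s,R}$.*

(d) *If $R,R'$ are disjoint and $x$ is nonconstant on each of them, then $h(R\cup R')\ll\deg_xN(R|R')$.*

*Proof.* (a) Each $x_s\notin\{0,1,\infty\}$ is itself a cross-ratio. The numerator and denominator of any cross-ratio are linear in the homogeneous coordinates of each of its four entries. This gives the two inequalities. For the last assertion, move three common values to $0,1,\infty$.

(b) The class $\sum_{Q\subset R}H_Q$ on $\overline M_R$ is base point free. By the proof of Lemma 2.1, it has positive degree on every curve. Hence it is ample, and a large multiple of it remains nef after adding $\pm D$.

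(c) We may assume $|x(R)|\ge3$. By (F1) and (F2), $\deg_x\psi_{s,R}$ is the degree of $\psi_s$ on the family given by the distinct points of $x(R\cup\{s\})$. Every cross-ratio is a quotient of forms of degree at most two in the Kapranov coordinates. So $h(R\cup\{s\})\le2\deg_x\psi_{s,R}$.

(d) Put $\nu=\deg_xN(R|R')$, and take $s,s'\in R$ with $x_s\ne x_{s'}$. We claim that $h(\{s,s'\}\cup R')\le4\nu$. This is trivial if the set carries at most three values. Otherwise, move $x_s$, $x_{s'}$ and a further value from $x(R')$ to $0,\infty,1$. Every remaining value is then a cross-ratio occurring in $N(R|R')$, and (a) gives the claim.

The claim also holds with $R$ and $R'$ interchanged, and this proves (d) when $|x(R')|=2$. When $|x(R')|\ge3$, combine the sets $\{s,s'\}\cup R'$ using (a). ∎

## 3. Auxiliary marked points

Let $K,K',V$ be pairwise disjoint subsets of a finite set $B$, with $|K|,|K'|\ge2$ and $V\ne\emptyset$. Add $1+2|V|$ new labels:
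$$B^+=B\sqcup\{o\}\sqcup\{y_v,y'_v:v\in V\}.$$

**Proposition 3.1.** *There are a closed subset $Z\subset\overline M_{B^+}$ and a nef integral divisor $G$ on $\overline M_{B^+}$ such that:*

(i) *$\pi_B$ maps $Z$ onto $\Delta(K|K')\subset\overline M_B$, with connected fibres;*

(ii) *$G$ has degree zero on every curve in $Z$;*

(iii) *$h(K\cup K'\cup V)\ll\deg_xG$ for all configurations $x$ that are nonconstant on both $K$ and $K'$.*

*Proof.* For each $v\in V$, consider the four pairs
$$
\begin{aligned}
&K'\ \big|\ K\cup\{o,y_v\}, &\qquad &K\cup\{o\}\ \big|\ \{v,y_v\},\\
&K\ \big|\ K'\cup\{o,y'_v\}, &\qquad &K'\cup\{o\}\ \big|\ \{v,y'_v\}.
\end{aligned}\tag{3.1}
$$
Let $Z$ be the intersection of the sets $\Delta(R|R')$ over all these pairs, and let $N$ be the sum of the corresponding divisors $N(R|R')$. Define a symmetric function $e$ by prescribing it on sets $U\ni o$:
$$e(U)=\begin{cases}2^{|V\setminus U|}&\text{if $U$ cuts both $K$ and $K'$,}\\0&\text{otherwise.}\end{cases}$$
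Put $E=D(e)$ and $G=\mu N+E$, where $\mu$ is a sufficiently large integer.

**Proof of (i).** Let $\Gamma$ be a stable pointed rational curve, and let $P$ be a set of at least two of its markings. Let $\Gamma_P$ be the smallest connected union of components containing $P$. Let $\rho_P:\Gamma\to\Gamma_P$ collapse each tail attached to $\Gamma_P$ to its point of attachment. The fibres of $\rho_P$ are connected.

The ways of adding a new marking $y$ are parametrized by $\Gamma$ itself. Let $P'$ be a nonempty set of old markings disjoint from $P$. The new stable curve lies in $\Delta(P\,|\,P'\cup\{y\})$ exactly when $\rho_P$ is constant on $P'\cup\{y\}$. Also, since $\Gamma$ is a tree of rational curves, a nonempty intersection of two connected closed subsets of $\Gamma$ is connected.

Clearly $\pi_B(Z)\subset\Delta(K|K')$. Starting from $\Gamma\in\Delta(K|K')$, we add the new markings one at a time.

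First add $o$. By (3.1), we need to land in $\Delta(K\,|\,K'\cup\{o\})\cap\Delta(K'\,|\,K\cup\{o\})$. The permitted positions form the intersection of the fibre of $\rho_K$ containing $K'$ with the fibre of $\rho_{K'}$ containing $K$. This intersection contains any node separating $K$ from $K'$. So it is nonempty and connected.

Next add $y_v$ to the curve obtained so far, which we again call $\Gamma$. The permitted positions form $\Gamma'\cap\Gamma''$, where $\Gamma'$ is the fibre of $\rho_{K'}$ containing $K\cup\{o\}$ and $\Gamma''$ is the fibre of $\rho_{K\cup\{o\}}$ containing $v$.

- If $v\in\Gamma'$, the intersection contains $v$.
- Otherwise $v$ lies on the tail complementary to $\Gamma'$. Since $\Gamma_{K\cup\{o\}}\subset\Gamma'$, the map $\rho_{K\cup\{o\}}$ collapses this complementary tail. So the node joining it to $\Gamma'$ lies in $\Gamma'\cap\Gamma''$.

In both cases the permitted set is nonempty and connected. The same argument applies to $y'_v$, and no pair in (3.1) involves two of the points $y_v,y'_v$. Thus $Z\to\Delta(K|K')$ is a composition of proper surjections with connected fibres. This proves (i).

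**Proof of (ii).** The divisor $N$ has degree zero on curves in $Z$. The divisor $E$ is a combination of boundary divisors $\delta_U$ with $U$ cutting both $K$ and $K'$. These miss $Z$ by (2.1).

**Nefness and (iii).** Let $x$ be a configuration and put $\nu=\deg_xN\ge0$. If $x$ is constant on $K$ or on $K'$, then $e$ vanishes on all unions of level sets. So $\deg_xG=\mu\nu\ge0$.

It remains to prove (iii), which then gives nefness by Lemma 2.1. Assume that $x$ is nonconstant on $K$ and on $K'$. Put $R=K\cup K'\cup V\cup\{o\}$.

*Case 1: $|x(K\cup\{o\})|\ge3$ or $|x(K'\cup\{o\})|\ge3$.* By symmetry assume the first. Move three values of $x(K\cup\{o\})$ to $0,1,\infty$. Lemma 2.2(a) and (d), applied to the first pair in (3.1), give
$$\deg x_s\ll\nu\qquad\text{for } s\in K\cup K'\cup\{o,y_v\}.$$
If $x_v=x_{y_v}$, this bounds $\deg x_v$ as well. If $x_v\ne x_{y_v}$, the same lemma applied to the pair $K\cup\{o\}\,|\,\{v,y_v\}$ gives $\deg x_v\ll\nu$. Hence $h(R)\ll\nu$.

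Since $E$ is pulled back from $\overline M_R$, Lemma 2.2(b) gives $|\deg_xE|\ll\nu$. So for $\mu$ large, independently of $x$, we have $\deg_xG\ge\nu\gg h(R)$.

*Case 2: $|x(K\cup\{o\})|=|x(K'\cup\{o\})|=2$.* Then $x(K)=\{x_o,x_a\}$ and $x(K')=\{x_o,x_{a'}\}$ for some $a\in K$ and $a'\in K'$ with $x_a,x_{a'}\ne x_o$. We allow $x_a=x_{a'}$.

A union of level sets $U\ni o$ cuts both $K$ and $K'$ exactly when $a,a'\notin U$. Moreover, $2^{|V\setminus U|}$ counts the subsets of $V$ disjoint from $U$. Therefore
$$\deg_xE=\sum_{V'\subset V}\deg_x\psi_{o,\{a,a'\}\cup V'}.$$
Every term is nonnegative. Apply Lemma 2.2(c) to the term with $V'=\{v\in V:x_v\ne x_o\}$. The set $\{o,a,a'\}\cup V'$ carries all the values in $x(R)$, so $h(R)\ll\deg_xE\le\deg_xG$. ∎

## 4. Proof of Theorem B

### 4.1. The divisor $\Lambda$

Let $A=\{1,2,3,4,5\}$ and $B=A\sqcup\{z_0,\dots,z_4\}$. Put $p=z_0$ and $q=z_4$. We abbreviate $\{1,2,5\}$ to $125$, and so on. Fix the following data.

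| $i$ | $K_i$ | $J_i$ | $a_i$ |
|---|---|---|---|
| 1 | $34$ | $123$ | $3$ |
| 2 | $125$ | $134$ | $4$ |
| 3 | $245$ | $13$ | $2$ |
| 4 | $135$ | $24$ | $4$ |

For $\emptyset\ne I\subsetneq A$, put
$$u_i(I)=\mathbf 1[I\cap J_i\ne\emptyset]-\mathbf 1[a_i\in I].$$
For $i<j$, the sets $I$ that cut neither $K_i$ nor $K_j$ are those in the following list and their complements:
$$(i,j;I)=(1,2;125),\quad(1,3;1),\quad(2,3;3),\quad(1,4;2),\quad(2,4;1235).\tag{4.1}$$
There are none for $(i,j)=(3,4)$. In each of the five cases,
$$u_i(I)=u_j(I)=1,\qquad u_i(A\setminus I)=u_j(A\setminus I)=0.$$
We may therefore define
$$u(I)=\begin{cases}u_i(I)&\text{if $I$ does not cut $K_i$,}\\0&\text{if $I$ cuts all four sets $K_i$.}\end{cases}$$
On $\overline M_{A\cup\{p,q\}}$, put
$$\Lambda=\sum_{\emptyset\ne I\subsetneq A}u(I)\,\delta_{I\cup\{p\}},\qquad \Lambda_i=\sum_{\emptyset\ne I\subsetneq A}u_i(I)\,\delta_{I\cup\{p\}}.$$

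Let $\sigma_i:\overline M_{A\cup\{p,q\}}\to\mathbb P^{|J_i|-1}$ be the map $\pi_{J_i\cup\{p,q\}}$ followed by the Kapranov morphism with $p=\infty$ and $q=0$. We list the coordinates $[t_a]_{a\in J_i}$ in increasing order of $a$. Then
$$\Lambda_i\sim\sigma_i^*\mathcal O(1).\tag{4.2}$$
Indeed, replacing $a_i$ by another element $a\in A$ changes $\Lambda_i$ by the difference of two fibres of $\pi_{\{p,q,a_i,a\}}$. So in proving (4.2) we may assume $a_i\in J_i$. Then $\Lambda_i$ is the pullback from $\overline M_{J_i\cup\{p,q\}}$ of $\sum_{\emptyset\ne I\subset J_i\setminus\{a_i\}}\delta_{I\cup\{p\}}$, which equals $\psi_p$ by (F3).

### 4.2. The nef line bundle $L$

Apply Proposition 3.1 four times in succession, enlarging the label set each time, with
$$K=K_i,\qquad K'=\{z_{i-1},z_i\},\qquad V=A\setminus K_i\qquad(i=1,\dots,4).$$
The final label set $S$ has $10+7+5+5+5=32$ elements.

Let $G_1,\dots,G_4$ be the pullbacks to $\overline M_S$ of the four nef divisors. Let $Z\subset\overline M_S$ be the intersection of the preimages of the four closed sets. Each $G_i$ has degree zero on curves in $Z$. Applying Proposition 3.1(i) at each stage, we see that
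$$\pi_B:Z\longrightarrow Y:=\bigcap_{i=1}^4\Delta\big(K_i\,\big|\,\{z_{i-1},z_i\}\big)\subset\overline M_B\tag{4.3}$$
is surjective with connected fibres.

**Lemma 4.1.** *For a sufficiently large integer $\mu'$, the divisor $L=\Lambda+\mu'(G_1+\dots+G_4)$ is nef.*

*Proof.* Let $x$ be a configuration. We have $\deg_x\Lambda\ge0$ in each of the following three cases.

- Suppose $x_p=x_q$. No union of level sets separates $p$ from $q$, so $\deg_x\Lambda=0$.
- Suppose $x$ is constant on some $K_i$. No union of level sets cuts $K_i$, so $\deg_x\Lambda=\deg_x\Lambda_i\ge0$ by (4.2).
- Suppose $x$ is nonconstant on every $K_i$ and $|x(A)|=2$. Both level sets of $x|_A$ cut every $K_i$, so $\deg_x\Lambda=0$.

In the remaining case, $x_p\ne x_q$, $|x(A)|\ge3$, and $x$ is nonconstant on every $K_i$. Let $i$ be the smallest and $j$ the largest index $l$ with $x_{z_{l-1}}\ne x_{z_l}$. Then $x_{z_{i-1}}=x_p$ and $x_{z_j}=x_q$. Proposition 3.1(iii) gives
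$$h(A\cup\{p\})\ll\deg_xG_i,\qquad h(A\cup\{q\})\ll\deg_xG_j .$$
By Lemma 2.2(a) and (b),
$$|\deg_x\Lambda|\ll h(A\cup\{p,q\})\ll\deg_x(G_1+\dots+G_4).$$
The constants do not depend on $x$, so Lemma 2.1 applies for large $\mu'$. ∎

### 4.3. The obstruction

Let $f:\overline M_S\to\mathbb P^r$ contract every curve of $L$-degree zero. On curves in $Z$, the divisors $L$ and $\Lambda$ have the same degree. Since (4.3) is a proper surjection with connected fibres, we obtain:

> $(*)$ If $W\subset Y$ is closed and connected, and $\Lambda$ has degree zero on every curve in $W$, then $f$ is constant on $Z\cap\pi_B^{-1}(W)$.

In particular, $f|_Z$ descends to a map of sets $\bar f:Y\to\mathbb P^r$.

Write $z[i,j)=\{z_i,\dots,z_{j-1}\}$. For a partition $\mathcal P$ of $B$ with at least three parts, consider the closed stratum
$$W(\mathcal P)=\bigcap_{P\in\mathcal P,\ |P|\ge2}\delta_P\ \cong\ \overline M_{\mathcal P}\times\prod_{P\in\mathcal P,\ |P|\ge2}\overline M_{P\sqcup\{*\}}.$$

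**Step 1: four morphisms.** Let $Y_i$ be the stratum $W(\mathcal P)$ whose parts are $z[0,i)$, $z[i,5)$, $K_i$ and the singletons of $A\setminus K_i$.

We have $Y_i\subset Y$. The tail $K_i$ gives the $i$-th condition in (4.3). For $l\ne i$, the points $z_{l-1},z_l$ lie on a common tail containing no point of $A$, which gives the $l$-th condition.

The divisor $\Lambda-\Lambda_i$ is supported on the $\delta_{I\cup\{p\}}$ with $I$ cutting $K_i$. These miss the image of $Y_i$, by (2.1) applied to the pair $K_i\,|\,\{p,q\}$. So $\Lambda|_{Y_i}\sim\sigma_i^*\mathcal O(1)$.

The points of $J_i\cup\{p,q\}$ lie in distinct parts, since $|J_i\cap K_i|\le1$. Hence $\sigma_i:Y_i\to\mathbb P^{|J_i|-1}$ is the composition of a projection, a forgetful map and a Kapranov morphism. It is therefore surjective with connected fibres. By $(*)$,
$$\bar f|_{Y_i}=\varphi_i\circ\sigma_i$$
for some map $\varphi_i:\mathbb P^{|J_i|-1}\to\mathbb P^r$.

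The map $\varphi_i$ is a morphism. Its graph is the image of the projective set $Z\cap\pi_B^{-1}(Y_i)$, so it is closed. The graph projects bijectively onto $\mathbb P^{|J_i|-1}$. In characteristic zero this projection is birational, so it is an isomorphism by Zariski's main theorem.

**Step 2: five identifications.** Fix $(i,j;I)$ in (4.1). For $l\in\{i,j\}$, let $\xi_l(t)\in\mathbb P^{|J_l|-1}$ have coordinate $t$ at the elements of $J_l\cap I$ and coordinate $1$ at the others. In all five cases $I$ cuts both $J_i$ and $J_j$. So $\xi_i$ and $\xi_j$ extend to linear embeddings of $\mathbb P^1$. We claim that
$$\varphi_i\circ\xi_i=\varphi_j\circ\xi_j.\tag{4.4}$$

Let $W$ be the stratum with the five parts
$$z[0,i),\qquad z[i,j),\qquad z[j,5),\qquad I,\qquad A\setminus I.$$
Then $W\subset Y$. Indeed, each of $K_i$ and $K_j$ lies in one part, and for $l\ne i,j$ the pair $\{z_{l-1},z_l\}$ lies in one part.

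Project $W$ to its factor $\overline M_{0,5}$ and forget the point $z[i,j)$. For $t\in k\setminus\{0,1\}$, let $W_t$ be the fibre over the point of $\overline M_{0,4}$ given by
$$\big(z[0,i),\ z[j,5),\ I,\ A\setminus I\big)=(\infty,0,t,1).$$
The set $W_t$ is connected. Its image in $\overline M_{A\cup\{p,q\}}$ consists of curves with $p$ and $q$ on the same component, so this image misses the support of $\Lambda$. By $(*)$, the map $\bar f$ is constant on $W_t$.

The set $W_t$ meets $Y_i$: let $z[i,j)$ collide with $z[j,5)$, and choose the tail containing $K_i$ so that a node splits off $K_i$. At such a point $\sigma_i=\xi_i(t)$, by (F3). Letting $z[i,j)$ collide with $z[0,i)$ and splitting off $K_j$ instead, we find a point of $W_t\cap Y_j$ where $\sigma_j=\xi_j(t)$. This proves (4.4) for general $t$, and hence on all of $\mathbb P^1$.

**Step 3: the $\varphi_i$ are constant.** By (4.4) at $t=1$, all four maps $\varphi_i$ send $[1:\dots:1]$ to the same point. Choose a hyperplane in $\mathbb P^r$ missing that point. Its pullback by $\varphi_i$ is the divisor of a homogeneous form $F_i$, which we normalize by $F_i(1,\dots,1)=1$.

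By (4.4), the four forms have a common degree $d\ge0$, and
$$
\begin{gathered}
F_1(t,t,1)=F_2(t,1,1),\\
F_1(1,t,1)=F_4(t,1)=F_2(t,t,1),\\
F_1(t,1,1)=F_3(t,1),\qquad F_2(1,t,1)=F_3(1,t).
\end{gathered}
$$
Let $\alpha_1,\alpha_2$ be the partial derivatives of $F_1$ with respect to its first two variables at $(1,1,1)$. Define $\beta_1,\beta_2$ in the same way for $F_2$. Differentiating the first two lines at $t=1$ gives
$$\alpha_1+\alpha_2=\beta_1,\qquad\alpha_2=\beta_1+\beta_2 .$$
Hence $\alpha_1+\beta_2=0$. The third line and Euler's identity for $F_3$ give $\alpha_1+\beta_2=d$.

Since $k$ has characteristic zero, $d=0$. So every $\varphi_i$ is constant, and $f$ is constant on $Z\cap\pi_B^{-1}(Y_1)$.

Finally, choose a curve $T\subset Z\cap\pi_B^{-1}(Y_1)$ that is not contracted by the surjection onto $\mathbb P^2$ induced by $\sigma_1$. Then $L\cdot T=\sigma_1^*\mathcal O(1)\cdot T>0$, and every $f$ as above contracts $T$. If a positive multiple of $L$ were base point free, its morphism would contract exactly the curves of $L$-degree zero, which is impossible. This proves Theorem B. ∎

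## 5. Proof of Theorem C

In this section, let $S=S_0\sqcup\{1,\dots,n\}$ with $|S_0|=g$. "Invariant" means invariant under permutations of $S_0$. We consider only partitions of $S$ with at least four parts, since all degrees vanish on the other types.

Say that a divisor $D$ is *positive on* a partition $\mathcal P$ if $\deg_xD\gg h(S)$ for configurations $x$ of type $\mathcal P$. Say that it *vanishes on* $\mathcal P$ if $j_{\mathcal P}^*D=0$. By Lemma 2.2(b):

> $(**)$ If $D$ is positive on $\mathcal P$ and $D'$ is arbitrary, then $tD+D'$ is positive on $\mathcal P$ for all large $t$.

**Proposition 5.1.** *Suppose that $n\ge m$ or $g\ge2^m$. There are a partition $\mathcal P_*$ of $S$ into $m$ parts and a rational invariant symmetric function $\eta$ such that:*

(a) *every symmetric function on $\mathcal P_*$ is the restriction of an invariant symmetric function on $S$;*

(b) *$D(\eta)$ vanishes on $\mathcal P_*$;*

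(c) *for each partition $\mathcal P$, either $D(\eta)$ is positive on $\mathcal P$, or a permutation of $S_0$ takes $\mathcal P$ to a coarsening of $\mathcal P_*$.*

*Proof for $n\ge m$.* Let $\mathcal P_*$ consist of $\{1\},\dots,\{m-1\}$ and the set $R$ of all other labels. For (a), extend by zero.

Take $D(\eta)=\sum_{|Q\cap R|\ge2}H_Q$, which satisfies (b). If a configuration $x$ is constant on $R$, its type is a coarsening of $\mathcal P_*$. Otherwise, move two values from $x(R)$ to $0,\infty$, and any third value to $1$. Every other value is then a cross-ratio occurring in $D(\eta)$. Lemma 2.2(a) gives (c).

*Proof for $g\ge2^m$.* Put $\ell=2^{m-1}-1$. Call $U\subset S$ *small* if $U\subset S_0$ and $|U|\le\ell$. Since $g>2\ell$, a set and its complement are never both small.

A function $\beta$ on $\{0,\dots,\ell\}$ with $\beta(0)=0$ defines an invariant symmetric function $\widehat\beta$. Its value is $\beta(|U|)$ on each small set $U$ and on its complement, and $0$ on all other sets.

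Let $\mathcal P_*$ consist of disjoint subsets of $S_0$ of sizes $1,2,4,\dots,2^{m-2}$, together with the rest of $S$. By uniqueness of binary expansions, the functions $\widehat\beta$ restrict to all symmetric functions on $\mathcal P_*$. This proves (a).

Call a partition *rooted* if the complement of one of its parts is small.

**Step 1: partitions that are not rooted.** Give the points of $S_0$ weight $1/\ell$ and the other points weight $1$. The total weight exceeds $2$. Hassett's reduction morphism [Ha, Theorems 2.1 and 4.1] maps $\overline M_S$ to a projective moduli space of weighted pointed curves. It collapses exactly the tails of total weight at most $1$. Let $\Theta_{-1}$ be the pullback of an invariant ample class. By averaging, it is given by a rational invariant symmetric function.

If $\mathcal P$ is rooted, the composition of $j_{\mathcal P}$ with the reduction morphism is constant. So $\Theta_{-1}$ vanishes on $\mathcal P$.

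Suppose that $\mathcal P$ is not rooted. For curves in $j_{\mathcal P}(M_{\mathcal P})$, the central component survives the reduction, together with its special points. So the composition is quasi-finite on $M_{\mathcal P}$. Its Stein factorization $\tau:\overline M_{\mathcal P}\to X$ is then an isomorphism over the open set $\tau(M_{\mathcal P})$, and $j_{\mathcal P}^*\Theta_{-1}$ is the pullback of an ample class on $X$.

A large twist of $\tau_*\mathcal O(-\sum_{Q\subset\mathcal P}H_Q)$ by this ample class is globally generated. Thus, for some $t>0$, the divisor $t\,j_{\mathcal P}^*\Theta_{-1}-\sum_{Q\subset\mathcal P}H_Q$ has no base points on $M_{\mathcal P}$. Hence $\Theta_{-1}$ is positive on $\mathcal P$.

**Step 2: rooted partitions.** Let $\epsilon_j(w)$ be the coefficient of $2^j$ in the binary expansion of $w$. For $0\le j\le m-2$, put
$$\beta_j(w)=(\ell-w)\,\epsilon_j(w),\qquad\Theta_j=D(\widehat{\beta_j}).$$
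Let $\mathcal P=\{P_0,\dots,P_s\}$ with $S\setminus P_0$ small and $s\ge3$. Put $w_r=|P_r|$ for $1\le r\le s$.

*Claim.* Suppose that for each $j'<j$, at most one $r$ has $\epsilon_{j'}(w_r)=1$. Let $J=\{r:\epsilon_j(w_r)=1\}$. Then $\Theta_j$ vanishes on $\mathcal P$ if $|J|\le1$, and is positive on $\mathcal P$ if $|J|\ge2$.

To prove the claim, label the parts by $0,\dots,s$. Identify symmetric functions on $\mathcal P$ with their restrictions to subsets $U\subset\{1,\dots,s\}$. For $I\subset\{1,\dots,s\}$, let $\chi_I(U)\in\{0,1\}$ be the parity of $|U\cap I|$. Let $I^+$ be whichever of $I$ and $I\cup\{0\}$ has even size.

If $|I|\le2$, then $D(\chi_I)=0$ by (F1). If $|I|\ge3$, then $D(\chi_I)$ is the pullback from $\overline M_{I^+}$ of
$$\kappa+\sum_{|U|\text{ even}}\delta_U .$$
This is an ample class plus an effective boundary divisor. In both cases, configurations of type $\mathcal P$ satisfy
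$$\deg_xD(\chi_I)\gg h(I^+).\tag{5.1}$$

By hypothesis, adding any of the $w_r$ produces no carry into position $j$. So the restriction of $\widehat{\beta_j}$ to $\mathcal P$ is $U\mapsto(\ell-\sum_{r\in U}w_r)\chi_J(U)$. We have the identity
$$2(1-\chi_{\{r\}})\chi_J=\chi_J+\chi_{J\triangle\{r\}}-\chi_{\{r\}},$$
where $\triangle$ denotes symmetric difference. Therefore
$$j_{\mathcal P}^*\Theta_j=\Big(\ell-\tfrac12\sum_{r=1}^sw_r\Big)D(\chi_J)+\tfrac12\sum_{r=1}^sw_r\,D(\chi_{J\triangle\{r\}}).$$
All the coefficients are positive. If $|J|\le1$, every term vanishes.

If $|J|\ge2$, then by (5.1) the heights of $J^+$ and of all the sets $(J\triangle\{r\})^+$ are $\ll\deg_x\Theta_j$. We combine these sets using Lemma 2.2(a).

- If $|J|=2$, the sets $J\cup\{0,r\}$ for $r\notin J$ share three labels and cover all labels.
- If $|J|\ge3$, the sets $J^+$ and $(J\cup\{r\})^+$ for $r\notin J$ all contain $J$, and they cover $\{1,\dots,s\}$. When $|J|$ is odd, $0\in J^+$. When $|J|$ is even, $0\in(J\setminus\{r\})^+$ for any $r\in J$, and this set shares at least three labels with $J$.

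In both cases $h(S)\ll\deg_x\Theta_j$. This proves the claim.

**Step 3: conclusion.** By Steps 1 and 2, each partition $\mathcal P$ is of one of two kinds.

- For some $j\ge-1$, the divisor $\Theta_j$ is positive on $\mathcal P$, and all earlier divisors in the list $\Theta_{-1},\dots,\Theta_{m-2}$ vanish on $\mathcal P$.
- The partition is rooted, and the $w_r$ have pairwise disjoint binary expansions. Then all the $\Theta_j$ vanish on $\mathcal P$, and a permutation of $S_0$ takes $\mathcal P$ to a coarsening of $\mathcal P_*$.

The partition $\mathcal P_*$ is of the second kind. Put $t_{m-2}=1$, and choose integers $t_{m-3},\dots,t_{-1}$ successively, each sufficiently large. There are finitely many partitions, so by $(**)$ the divisor $D(\eta)=\sum t_j\Theta_j$ is positive on all partitions of the first kind. This gives (b) and (c). ∎

*Proof of Theorem C.* Let $b$ be an invariant symmetric function. Lemma 2.1, Proposition 5.1 and $(**)$ give
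$$j_{\mathcal P_*}^*D(b)\text{ is nef}\quad\Longrightarrow\quad D(b+t\eta)\text{ is nef for all large }t.\tag{5.2}$$
Taking $b=0$ shows that $D(\eta)$ is nef. For $g=0$ this proves the theorem, with $\iota=j_{\mathcal P_*}$.

For $g\ge1$, let $\mathrm{fl}:\overline M_S\to\overline M_{g,n}$ attach a fixed one-pointed rational nodal curve of arithmetic genus one at each point of $S_0$. Put $\iota=\mathrm{fl}\circ j_{\mathcal P_*}$.

With the convention $\delta_{0,\{s\}}=-\psi_s$, every divisor on $\overline M_{g,n}$ can be written as
$$D=a\lambda-b_{\rm irr}\delta_{\rm irr}-\sum b_{i,I}\delta_{i,I}.$$
The restriction formulas [AC, §3] give $\mathrm{fl}^*D=D(b)$, where $b(U)=b_{|U\cap S_0|,\,U\setminus S_0}$. Every invariant symmetric function arises in this way. So $\iota^*$ is surjective by Proposition 5.1(a).

We use two results of Gibney, Keel and Morrison.

- By [GKM, Theorem 0.3], $D$ is nef if and only if $\mathrm{fl}^*D$ is nef and $D$ is nonnegative on all one-dimensional boundary strata.
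- By [GKM, Theorems 2.1 and 2.2], these strata are of six types. Those of the sixth type are, numerically, images of curves under $\mathrm{fl}$. Up to positive factors, the degrees of $D$ on the other five types have the form
$$a-12b_{\rm irr}+b_{1,\emptyset},\quad b_{\rm irr},\quad b_{i,I},\quad 2b_{\rm irr}-b_{i,I},\quad b_{i,I}+b_{j,J}-b_{i+j,I\sqcup J}.\tag{5.3}$$

As in [GKM, §4], there is a divisor $D_0$ with $\mathrm{fl}^*D_0=0$ for which all the numbers (5.3) are positive. Explicitly, take
$$b(U)=|U|\cdot|S\setminus U|,\qquad b_{\rm irr}=|S|^2,\qquad a=13|S|^2.$$
Positivity in (5.3) is immediate. This function $b$ is the sum, over all pairs of labels, of the indicator that $U$ cuts the pair. So $D(b)=0$ by (F1). It follows that whenever $\mathrm{fl}^*D'$ is nef, $D'+t'D_0$ is nef for all large $t'$.

Now suppose that $\iota^*D$ is nef. Choose a $\mathbb Q$-divisor $H'$ with $\mathrm{fl}^*H'=D(\eta)$. By (5.2), both $\mathrm{fl}^*(tH')$ and $\mathrm{fl}^*(D+tH')$ are nef for a large integer $t$. For a large integer $t'$, the divisor $H=tH'+t'D_0$ has the required properties. ∎

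## 6. Proof of Theorem A

Let $L$ and $T$ be as in Theorem B. Let $\mathcal C$ be the set of curves on $\overline M_{0,32}$ of $L$-degree zero. Let $\Phi_0$ be the face of $\operatorname{Nef}(\overline M_{0,32})$ consisting of the classes that vanish on $\mathcal C$, and let $c$ be its codimension. By Keel's formula for the Picard number [Ke92],
$$c\le\rho(\overline M_{0,32})=2^{31}-\binom{32}{2}-1<2^{31}.$$

Take $\iota$ from Theorem C with $m=32$, and put
$$\Phi=\{D\in\operatorname{Nef}(\overline M_{g,n}) : D\cdot\iota_*\Gamma=0\text{ for all }\Gamma\in\mathcal C\}.$$
This is a face of the nef cone.

If $\iota^*D\in\Phi_0$, then Theorem C writes $D=(D+H)-H$ as a difference of two elements of $\Phi$. Since $\iota^*$ is surjective, it follows that
$$\iota^*\Phi=\Phi_0,\qquad\operatorname{span}\Phi=(\iota^*)^{-1}(\operatorname{span}\Phi_0).$$
So $\Phi$ has codimension $c$.

Consider the linear function $\theta(D)=D\cdot\iota_*T$, which is nonnegative on $\Phi$. By Theorem C there is a rational class $\widetilde L\in\Phi$ with $\iota^*\widetilde L=L$. It satisfies $\theta(\widetilde L)>0$, so $\Phi\cap\ker\theta$ is a proper face of $\Phi$.

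If $D\in\Phi$ is semiample, then a multiple of $\iota^*D$ defines a morphism contracting every curve in $\mathcal C$. By Theorem B this morphism contracts $T$, so $\theta(D)=0$. This proves (1). A multiple of $\widetilde L$ gives (2).

For (3), take the face $\Phi^\vee=\overline{\mathrm{NE}}(\overline M_{g,n})\cap\Phi^\perp$, which has dimension at most $c$. It contains $\iota_*\Gamma$ for all $\Gamma\in\mathcal C$. It does not contain $\iota_*T$, since $\theta(\widetilde L)>0$. By Theorem B, any morphism to a projective variety that contracts all the curves $\iota(\Gamma)$ also contracts $\iota(T)$. Its relative cone of curves therefore cannot be $\Phi^\vee$. ∎

## References

[AC] E. Arbarello and M. Cornalba, *Calculating cohomology groups of moduli spaces of curves via algebraic geometry*, Publ. Math. IHÉS 88 (1998).

[Br] L. Braun, *The moduli space of stable rational curves with seven marked points is not a Mori Dream Space*, arXiv:2611.41144.

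[CT] A.-M. Castravet and J. Tevelev, *$\overline M_{0,n}$ is not a Mori dream space*, Duke Math. J. 164 (2015).

[Ch] D. Choi, *Extremal effective curves and non-semiample line bundles on $\overline{\mathrm M}_{g,n}$*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2026); arXiv:2511.02019. Numbering refers to the November 2025 version.

[Co] M. Cornalba, *On the projectivity of the moduli spaces of curves*, J. Reine Angew. Math. 443 (1993).

[Fa] G. Farkas, *The global geometry of the moduli space of curves*, in Algebraic Geometry, Seattle 2005, Proc. Sympos. Pure Math. 80 (2009).

[Fe] M. Fedorchuk, *Semiampleness criteria for divisors on $\overline M_{0,n}$ and on $\overline M_g$*, arXiv:1407.7839.

[FM] M. Fedorchuk and A. Mellit, *Symmetric and non-symmetric F-conjectures are equivalent*, arXiv:2507.12434.

[GKM] A. Gibney, S. Keel and I. Morrison, *Towards the ample cone of $\overline M_{g,n}$*, J. Amer. Math. Soc. 15 (2002).

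[Ha] B. Hassett, *Moduli spaces of weighted pointed stable curves*, Adv. Math. 173 (2003).

[Ka] M. Kapranov, *Chow quotients of Grassmannians. I*, Adv. Soviet Math. 16, Part 2 (1993).

[Ke92] S. Keel, *Intersection theory of moduli space of stable $n$-pointed curves of genus zero*, Trans. Amer. Math. Soc. 330 (1992).

[Ke99] S. Keel, *Basepoint freeness for nef and big line bundles in positive characteristic*, Ann. of Math. 149 (1999).

[Ko] J. Kollár, *Two examples of surfaces with normal crossing singularities*, arXiv:0705.0926.

[MS] H.-B. Moon and D. Swinarski, *On the $S_n$-invariant F-conjecture*, arXiv:1606.02232.
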